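# Self-avoiding walk is ballistic on hyperbolic and acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a nonamenable graph with a quasi-transitive group of automorphisms that acts on a Gromov hyperbolic space, with a loxodromic element and with vertex stabilizers having bounded orbits. We prove that the critical two-point function of self-avoiding walk on $G$ is a bounded operator on $\ell^2$. It follows that the walk is ballistic, that the number of $n$-step walks is comparable to $\mu^n$, and that polygons are exponentially rarer than walks. This covers every Cayley graph of every non-elementary hyperbolic group and of every finitely generated acylindrically hyperbolic group.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite, simple graph with graph distance $\rho$. Assume that $G$ is *quasi-transitive*, meaning that its automorphism group has finitely many vertex orbits. The graph is *nonamenable* if $\inf|\partial A|/|A|>0$ over finite nonempty $A\subset V$.

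Let $S_n(x,y)$ be the number of $n$-step self-avoiding walks (SAWs) from $x$ to $y$, and put $c_n(x)=\sum_yS_n(x,y)$. The connective constant $\mu=\lim c_n(x)^{1/n}$ exists and does not depend on $x$ [10]. Write $\mathbb P_{n,x}$ for the uniform measure on $n$-step SAWs from $x$.

It is conjectured that self-avoiding walk is ballistic on every nonamenable Cayley graph; see Duminil-Copin and Hammond [6, Question 5] and Benjamini [1]. It is also believed that polygons grow at a rate strictly below $\mu$ on every nonamenable transitive graph [8, 22].

### Previous results

- **Planar tilings.** Panagiotis [22], extending Madras and Wu [18], proved both statements for the regular tilings of the hyperbolic plane. He obtained $c_n\asymp\mu^n$ for all these tilings except $\{3,7\}$ and $\{7,3\}$.
- **Large girth.** Nachmias and Peres [19] proved positive speed and the bubble condition when the girth is large in terms of the spectral radius.
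- **Nonunimodular graphs.** Hutchcroft [12] proved ballisticity, the bubble condition and $c_n\asymp\mu^n$ when there is a transitive nonunimodular group of automorphisms.
- **Infinitely many ends.** Lehner, Lindorfer and Panagiotis [15], following Li [16], proved ballisticity and sharp asymptotics for $c_n$ on large classes of such graphs. They obtain ballisticity and $c_n\asymp\mu^n$ on all transitive ones.
- **A continuum model.** Benjamini and Panagiotis [2] proved linear expected displacement for a continuous walk in $\mathbb H^d$, using rotations of $\mathbb H^d$.

To my knowledge, the conjectures were open for general hyperbolic groups, even for arbitrary Cayley graphs of surface groups or of closed hyperbolic 3-manifold groups. For percolation, the analogous $\ell^2$ bound was proved for hyperbolic graphs [13], for acylindrically hyperbolic groups [4], and recently for all nonamenable quasi-transitive graphs [21]. Those proofs use the product structure of percolation, which self-avoiding walk lacks.

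### Results

An isometry $g$ is *loxodromic* if $n\mapsto g^nx$ is a quasi-isometric embedding of $\mathbb Z$. Our hypothesis is the following.

> **(L)** Some $H\le\operatorname{Aut}(G)$ with finitely many vertex orbits acts isometrically on a geodesic Gromov hyperbolic space $X$. The stabilizers of vertices of $G$ have bounded orbits in $X$, and some element of $H$ is loxodromic.

The action need not be proper or non-elementary, and $X=\mathbb R$ is allowed. All operator norms below are on $\ell^2$ with counting measure.

**Theorem 1.** *Let $G$ be nonamenable and satisfy (L). There are $c,C>0$ such that*
$$\|S_n\|\le Ce^{-cn}\mu^n\qquad(n\ge0),\tag{1}$$
*and the following hold for all $x,y\in V$ and $n\ge2$.*

**(a)** $\mathbb P_{n,x}\big(\rho(\omega_0,\omega_n)\le cn\big)\le Ce^{-cn}$.

**(b)** $c\mu^n\le c_n(x)\le C\mu^n$.

**(c)** *The critical two-point function $Z=\sum_n\mu^{-n}S_n$ satisfies $Z(x,y)\le Ce^{-c\rho(x,y)}$ and the bubble condition $\sum_yZ(x,y)^2\le C$.*

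**(d)** *At most $Ce^{-cn}\mu^n$ self-avoiding polygons of length $n$ pass through $x$.*

**(e)** *With $\mathbb P_{n,x}$-probability at least $1-C/n$, we have $\rho(\omega_i,\omega_j)\ge c|i-j|-C\log n$ for all $i,j$. If $G$ is hyperbolic, then on this event $\omega$ is within Hausdorff distance $O(\log n)$ of any geodesic joining its endpoints.*

**Corollary 2.** *These conclusions hold for:*

1. *every Cayley graph of a finitely generated nonamenable group that has a finite-index subgroup acting on a hyperbolic space with a loxodromic element;*
2. *every nonamenable quasi-transitive hyperbolic graph;*
3. *every nonamenable graph with a graph height function in the sense of Grimmett and Li [9], for example $G_0\times\mathbb Z$ with $G_0$ nonamenable and quasi-transitive.*

*Proof.* In case 1, vertex stabilizers are trivial. In case 2, take $X=G$; a cobounded action on an unbounded hyperbolic space has a loxodromic element [3, §3]. In case 3, the group preserving height differences acts on $\mathbb R$ by translations. This action is nontrivial, and vertex stabilizers act trivially. ∎

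Case 1 includes non-elementary hyperbolic groups and acylindrically hyperbolic groups, such as mapping class groups of closed hyperbolic surfaces and $\operatorname{Out}(F_n)$ for $n\geq 2$. It also includes all groups surjecting onto these, and all nonamenable groups with positive virtual first Betti number. Case 2 gives (b) for the two tilings left open in [22].

We do not prove the conjectures for all nonamenable graphs. For example, case 1 does not apply to torsion groups or to $\mathrm{SL}_3(\mathbb Z)$.

### Method

We take one cue, the use of farthest points, from Shchur's proof of the quantitative Morse lemma [23] (corrected in [7]). There, a path is cut repeatedly, guided by a farthest point. Each cut costs a fixed constant, and a contraction estimate controls the accumulated cost.

Here we cut a SAW at successive farthest points. Hyperbolicity lets us complete each piece, at a fixed cost, to a *block*, and blocks can be concatenated freely. Nonamenability then supplies the contraction: the kernel of long blocks has small operator norm, which absorbs the cost of every cut.

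The cutting also generalizes the Hammersley–Welsh decomposition [11], which Hutchcroft used in [12]. Blocks replace Kesten's bridges [14], and the operator viewpoint comes from [13].

### Conventions

Put $z=1/\mu\le1$. The *kernel* of a family of walks has $(x,y)$ entry $\sum z^{|\omega|}$, summed over its members from $x$ to $y$. Concatenations are dominated entrywise by products of kernels.

For nonnegative kernels, entrywise domination implies domination of norms. If all row and column sums are at most $b$, then the norm is at most $b$ (Schur's test).

A "bounded" quantity depends only on $G$, the action, and choices fixed once and for all. We write $\omega[s,t]$ for a subwalk, and sometimes identify a walk with its vertex set.

## 2. Geometry

For a pseudometric $d$, put $(x|y)_w=\frac12\big(d(x,w)+d(y,w)-d(x,y)\big)$. This is 1-Lipschitz in each argument, is at most $d(x,w)$, and satisfies
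$$(x|u)_v+(x|v)_u=d(u,v).\tag{2}$$
We call $d$ *$\delta$-hyperbolic* if $(x|v)_w\ge\min\{(x|y)_w,(y|v)_w\}-\delta$ always holds. We mostly use this in the form
$$(x|v)_w\le t\ \text{ and }\ (y|v)_w>t+\delta\quad\Longrightarrow\quad(x|y)_w\le t+\delta.\tag{3}$$

We also use the Morse lemma [7, 23]. In a geodesic $\delta$-hyperbolic space, a $(\lambda,c)$-quasi-geodesic is within Hausdorff distance $92\lambda^2(c+\delta)$ of any geodesic with the same endpoints.

Given a bi-infinite walk $\gamma$ and a constant $\kappa$, a *forward ray* is an infinite walk that takes at most $\kappa$ arbitrary steps and then follows $h\gamma_0,h\gamma_1,\dots$ for some $h\in H$. A *backward ray* follows $h\gamma_0,h\gamma_{-1},\dots$ instead.

**Lemma 3.** *Assume (L). There are an $H$-invariant, integer-valued, hyperbolic pseudometric $d\le\rho$ on $V$, a bi-infinite SAW $\gamma$, an element $a\in H$, an integer $\ell\ge1$ with $a\gamma_t=\gamma_{t+\ell}$, and a constant $\kappa$, such that:*

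**(i)** *$d(\gamma_s,\gamma_t)\to\infty$ as $|s-t|\to\infty$, and $(\gamma_s|\gamma_u)_{\gamma_t}\le\kappa$ for $s\le t\le u$.*

**(ii)** *For all $p,q\in V$ there are rays $\alpha$ from $p$ and $\beta$ from $q$, one forward and the other backward, with $(\alpha_t|q)_p\le\kappa$ and $(\beta_t|p)_q\le\kappa$ for all $t\ge0$.*

*Proof.* Fix $x_0\in X$ and orbit representatives $v_i\in V$. For $v\in Hv_i$, put $X_v=\{hx_0:hv_i=v\}$. These sets are equivariant and have uniformly bounded diameters. The Hausdorff distance $d_0(u,v)$ between $X_u$ and $X_v$ is therefore an invariant $\delta_0$-hyperbolic pseudometric for some $\delta_0$. There are finitely many orbits of edges, so after rescaling $X$ we have $d_0\le\rho$.

Let $g$ be loxodromic. Choose $n\ge1$ and $v\in V$ minimizing $\ell=\rho(v,g^nv)$, and put $a=g^n$. Then $\ell\ge1$, because stabilizers have bounded orbits. Let $\gamma$ be the concatenation of the $\langle a\rangle$-translates of a shortest path from $v$ to $av$.

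A self-intersection of $\gamma$ would give $\gamma_i=a^k\gamma_j$ with $0\le i,j<\ell$ and $k\ne0$, contradicting minimality. Also, $\gamma$ maps to a quasi-geodesic in $X$, so the Morse lemma gives (i) for $d_0$, with some constant $\kappa_0$. Let $\xi^\pm\in\partial X$ be the endpoints of this quasi-geodesic.

*Case 1: $H$ fixes neither endpoint.* We use the standard extension argument. Choose $f\in H$ with $f\xi^+\ne\xi^+$. Then
$$\Lambda=\sup_{s,t\ge0}(\gamma_s|f\gamma_t)_{\gamma_0}<\infty.$$
By hyperbolicity, for every $x$, one of the half-lines $\gamma[0,\infty)$ and $f\gamma[0,\infty)$ satisfies $(x|y)_{\gamma_0}\le\Lambda+\delta_0$ at all its vertices $y$.

Each $q$ is at bounded graph distance from some $h\gamma_0$. Taking $x=h^{-1}p$ and translating by $h$ gives a forward ray $\beta$ from $q$ with $(\beta_t|p)_q$ bounded. The same argument with $\xi^-$ gives backward rays. Thus (ii) holds for $d_0$.

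*Case 2: $H$ fixes an endpoint.* Reversing $\gamma$ if necessary, assume it fixes $\xi^+$. Put
$$b(x)=\limsup_{t\to\infty}\big(d_0(x,\gamma_t)-d_0(\gamma_0,\gamma_t)\big).$$
For fixed $x,y$, consider $d_0(x,w)-d_0(y,w)=2(y|w)_x-d_0(x,y)$. By hyperbolicity, this varies by at most $2\delta_0$ among points $w$ sufficiently close to $\xi^+$. Both $\gamma_t$ and $h^{-1}\gamma_t$ tend to $\xi^+$, so $b(hx)-b(hy)$ is within $2\delta_0$ of $b(x)-b(y)$. Hence
$$d_1(x,y)=\sup_{h\in H}|b(hx)-b(hy)|$$
is an invariant pseudometric, at most $d_0$, and within $2\delta_0$ of $|b(x)-b(y)|$. In particular, it is hyperbolic.

For $s\le t$ we have $b(\gamma_s)-b(\gamma_t)\ge d_0(\gamma_s,\gamma_t)-2\kappa_0$. This gives (i) for $d_1$. It also shows that, up to bounded error, $b$ decreases along forward rays and increases along backward rays. For (ii), take a forward ray from whichever of $p,q$ has smaller $b$, and a backward ray from the other.

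Finally, put $d=\lceil d_0\rceil$ in Case 1 and $d=\lceil d_1\rceil$ in Case 2, and enlarge the constants. ∎

Fix these objects and a hyperbolicity constant $\delta$ for $d$. From now on, Gromov products refer to $d$. Put
$$K=\kappa+\delta,\qquad R_0=2\kappa+4\delta+1.$$
If $d(p,q)\ge R_0$, then the rays in (ii) satisfy
$$(\alpha_s|\beta_t)_p\le K,\qquad(\alpha_s|\beta_t)_q\le K,\qquad\alpha\cap\beta=\emptyset.\tag{4}$$
Indeed, (2) gives $(\alpha_s|p)_q>\kappa+\delta$, so (3) gives the bound at $q$. The bound at $p$ is symmetric. A common vertex $x$ would give $d(p,q)\le(x|x)_p+(x|x)_q\le2K<R_0$.

## 3. Blocks

Fix an integer $N\geq1$ coprime to $\ell$ such that
$$D:=d(\gamma_0,\gamma_N)>4K+3\delta.$$
A *marker* is an $H$-translate of the walk $m_0=\gamma[0,N]$. The group $H$ acts transitively on the set $\mathcal M$ of markers. Distances involving markers mean graph distances from their first vertices. Boundedly many markers start at each vertex.

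A *block of size $n$* is a SAW $\omega[0,n+N]$, where $n$ is a positive multiple of $N$, such that $\omega[0,N]$ and $\omega[n,n+N]$ are markers and
$$(\omega_0|\omega_t)_{\omega_N}\le K\qquad(N\le t\le n+N),\tag{B1}$$
$$(\omega_t|\omega_{n+N})_{\omega_n}\le K\qquad(0\le t\le n).\tag{B2}$$
The block goes *from* its first marker *to* its last.

A *cut set* of an arbitrary walk $\omega[0,n+N]$ is a set $\{0=t_0<\dots<t_k=n\}$, with $k\geq1$, such that each $\omega[t_i,t_{i+1}+N]$ is a block. Thus consecutive blocks share a marker. A block is *irreducible* if its only cut set is $\{0,n\}$.

**Lemma 4.** *A walk that has a cut set is self-avoiding. It has exactly one cut set whose blocks are all irreducible.*

*Proof.* Put $u_i=\omega_{t_i}$ and $v_i=\omega_{t_i+N}$. We prove by downward induction on $i$ that
$$(u_i|y)_{v_i}\le K+\delta\qquad\text{for }y=\omega_t,\ t\ge t_i+N.\tag{5}$$
This is trivial for $i=k$, and it follows from (B1) if $t\le t_{i+1}+N$.

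Otherwise write $w=v_i$, $u=u_{i+1}$ and $v=v_{i+1}$. By induction and (2), $(y|v)_u\ge D-K-\delta>K+\delta$. By (B2), $(w|v)_u\le K$. So (3) gives $(w|y)_u\le K+\delta$, and
$$(y|v)_w=d(w,u)+(y|v)_u-(w|y)_u-(w|v)_u\ge D-3K-2\delta>K+\delta.$$
Since $(u_i|v)_w\le K$ by (B1), another application of (3) proves (5).

Symmetrically, $(x|v_i)_{u_i}\le K+\delta$ for $x=\omega_s$ with $s\le t_i$. Since $D>2K+2\delta$, identity (2) shows that $\omega_s\ne\omega_t$ whenever $s\le t_i$ and $t\ge t_i+N$. Any other pair of distinct times lies in a common block. Hence $\omega$ is self-avoiding.

Next we show that the union of two cut sets is a cut set. Let $s<t$ be consecutive in the union. Both are multiples of $N$, and markers start at both. The walk $\omega[s,t+N]$ is an initial segment of a block from a cut set containing $s$, so it satisfies (B1). It is a final segment of a block from a cut set containing $t$, so it satisfies (B2).

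There is therefore a largest cut set. A cut set has only irreducible blocks exactly when it cannot be refined, that is, when it is the largest one. ∎

**Lemma 5.** *For every $\Lambda$ there is $T$ with the following property. Let $\zeta$ be a bi-infinite SAW, let $i\le j$, and let $g,h\in H$. Suppose that $\zeta_{i-t}=g\gamma_{-t}$ and $\zeta_{j+t}=h\gamma_t$ for $t\ge0$, and that*
$$(\zeta_s|\zeta_t)_{\zeta_r}\le\Lambda\qquad\text{whenever }r\in\{i,j\}\text{ and }s\le r\le t.$$
*Then $\zeta[i,j]$ extends along $\zeta$, by at most $T$ steps at each end, to a block from $ga^{-k}m_0$ to $ha^{k'}m_0$ for some $k,k'\ge0$.*

*Proof.* Take $t\geq j$ with $t-j$ large enough, in terms of $\Lambda$ only, that $d(\zeta_j,\zeta_t)>\Lambda+K$. We claim that $(\zeta_s|\zeta_{t+N})_{\zeta_t}\le K$ for all $s\le t$.

For $s\ge j$, this follows from Lemma 3(i). For $s<j$, identity (2) gives $(\zeta_s|\zeta_j)_{\zeta_t}>\kappa+\delta$. Also $(\zeta_{t+N}|\zeta_j)_{\zeta_t}\le\kappa$, so (3) proves the claim.

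Thus (B2) holds if the last marker starts at time $j+k'\ell$ with $k'$ large. Symmetrically, (B1) holds if the first marker starts at time $i-k\ell$ with $k$ large. Since $\gcd(\ell,N)=1$, increasing $k'$ by less than $N$ makes the size a multiple of $N$. ∎

## 4. The contraction estimate

For $m,m'\in\mathcal M$, let $I(m,m')$ be the sum of $z^{\text{size}}$ over irreducible blocks from $m$ to $m'$. Let $B_R(m,m')$ be the same sum over all blocks of size at least $R$.

**Lemma 6.** *The row sums of $I$ are constant and at most 1. So are its column sums.*

*Proof.* Replace $z$ by $\lambda\in(0,z)$. By transitivity, the row sums have a common value $\iota(\lambda)$. By Lemma 4, distinct sequences of irreducible blocks with matching markers form distinct SAWs. Hence
$$\sum_{k\ge1}\iota(\lambda)^k\le\lambda^{-N}\sum_nc_n(\gamma_0)\lambda^n<\infty,$$
so $\iota(\lambda)<1$. Let $\lambda\uparrow z$. For column sums, count walks ending with a given marker. ∎

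Let $\sim$ be the equivalence relation on $\mathcal M$ generated by the existence of a block from one marker to another.

**Lemma 7.** *There are finitely many equivalence classes. There is $r_1$ such that every vertex is within distance $r_1$ of a marker in each class.*

*Proof.* The walk $\gamma[0,N\ell+N]$ is a block, so $hm_0\sim ha^Nm_0$ for all $h\in H$.

We first find $r_0$ such that, whenever $d(p,q)\ge R_0$, there are equivalent markers within distance $r_0$ of $p$ and $q$ respectively. Take the rays of Lemma 3(ii). Interchanging $p$ and $q$ if necessary, their terminal half-lines are $g\gamma(-\infty,0]$ and $h\gamma[0,\infty)$. These are disjoint by (4). Joining them by a shortest path gives a bi-infinite SAW $\zeta$ that eventually follows both.

All but finitely many vertices of $\zeta$ lie on the two rays. So by (4), Lemma 5 applies with some finite $\Lambda$, after multiplying $g$ and $h$ on the right by suitable powers of $a$. Hence $ga^km_0\sim ha^{k'}m_0$ for some integers $k,k'$. We may reduce $k$ and $k'$ modulo $N$, which gives a uniform $r_0$.

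The group $H$ permutes the classes transitively. Let $H_0$ be the stabilizer of the class of $m_0$. Fix $p_1,p_2$ with $d(p_1,p_2)\ge2R_0$. List the finitely many markers within distance $r_0$ of $\{p_1,p_2\}$ as $e_im_0$, and those within distance $r_0$ of $\gamma_0$ as $f_jm_0$.

For every $h\in H$, the vertex $h\gamma_0$ has $d$-distance at least $R_0$ from $p_1$ or from $p_2$. So $hf_jm_0\sim e_im_0$ for some $i,j$. Therefore
$$H=\bigcup_{i,j}e_iH_0f_j^{-1}.$$
Each set in this union is a coset of a conjugate of $H_0$. By Neumann's lemma [20], if finitely many cosets of subgroups cover a group, then one of the subgroups has finite index. Thus $H_0$ has finite index, and so has finitely many orbits on $V$. Both assertions follow. ∎

The next lemma is the only place where nonamenability is used. We use it through the Cheeger inequality [5]:
$$\|\psi\|_2^2\le C\sum_{xy\in E}|\psi(x)-\psi(y)|^2\qquad(\psi\in\ell^2(V)).\tag{6}$$

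**Lemma 8.** *The spectral radius of $I$ on $\ell^2(\mathcal M)$ is less than 1.*

*Proof.* Put $Q=(I+I^{\mathsf T})/2$. Then $|\langle I\varphi,\varphi\rangle|\le\langle Q|\varphi|,|\varphi|\rangle$. The spectral radius is at most the numerical radius, so it suffices to prove $\|Q\|<1$.

Suppose not. By Lemma 6, there are nonnegative unit vectors $\varphi_n$ with $\langle Q\varphi_n,\varphi_n\rangle\to1$, and
$$\sum_{m,m'}Q(m,m')\big(\varphi_n(m)-\varphi_n(m')\big)^2\le2-2\langle Q\varphi_n,\varphi_n\rangle\longrightarrow0.\tag{7}$$

Let $\mathcal E_r(\varphi)$ be the sum of $(\varphi(m)-\varphi(m'))^2$ over equivalent pairs at distance at most $r$. For fixed $r$, these pairs form finitely many $H$-orbits. Since blocks decompose into irreducible blocks, a representative pair of each orbit can be joined by a finite sequence of markers with $Q>0$ at each step.

Translate these sequences. Every pair in the sum is then joined by a sequence of bounded length and diameter, along which $Q$ is bounded below. Each step is used by boundedly many pairs. By Cauchy–Schwarz and (7), $\mathcal E_r(\varphi_n)\to0$ for every fixed $r$.

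For each class $\mathcal C$ and vertex $x$, choose $m_{\mathcal C}(x)\in\mathcal C$ within distance $r_1$ of $x$. Put $\psi_{n,\mathcal C}(x)=\varphi_n(m_{\mathcal C}(x))$. The map $m_{\mathcal C}$ has fibres of bounded size, so $\psi_{n,\mathcal C}\in\ell^2(V)$, and (6) gives
$$\|\psi_{n,\mathcal C}\|_2^2\le C\,\mathcal E_{2r_1+1}(\varphi_n)\longrightarrow0.$$
Now compare each marker $m$, with class $\mathcal C$ and first vertex $x$, to $m_{\mathcal C}(x)$. Summing over $m$ gives
$$1=\|\varphi_n\|_2^2\le C\sum_{\mathcal C}\|\psi_{n,\mathcal C}\|_2^2+2\mathcal E_{r_1}(\varphi_n)\longrightarrow0,$$
a contradiction. ∎

**Proposition 9.** *We have $\|B_0\|<\infty$, and $\|B_R\|\to0$ as $R\to\infty$.*

*Proof.* Lemma 4 gives $B_0\le\sum_{k\ge1}I^k$, and Lemma 8 gives $\sum_k\|I^k\|<\infty$.

Let $I_{\ge s}$ be the part of $I$ coming from blocks of size at least $s$. Its row and column sums are constant and are tails of convergent series. Hence $\|I_{\ge s}\|\to0$ as $s\to\infty$.

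A block of size at least $R$ with at most $k_0$ irreducible factors has a factor of size at least $R/k_0$. Since $\|I\|\le1$,
$$\|B_R\|\le k_0^2\,\|I_{\ge R/k_0}\|+\sum_{k>k_0}\|I^k\|.$$
Let $R\to\infty$ and then $k_0\to\infty$. ∎

## 5. Farthest points

By Lemma 3(i), there is an integer $T_0$ such that every ray $\beta$ satisfies
$$d(\beta_0,\beta_t)\ge2R_0\qquad(t\ge T_0).\tag{8}$$
Put $L=2T_0$. For finite nonempty $A\subset V$, let $A^+=\{x:\rho(x,A)\le L\}$. Since a ray starts at every vertex, $\operatorname{diam}_dA^+\ge2R_0$.

A *tip* of $A$ is a vertex $q\in A^+$ that maximizes $d(o,\cdot)$ on $A^+$ for some $o\in V$. A *foot* of $q$ is a vertex of $A$ nearest to $q$ in graph distance. These notions pass to subsets:

> **Heredity.** If $v\in A'\subset A$ and $v$ is a foot of a tip $q$ of $A$, then $q$ is a tip of $A'$ with foot $v$.

**Lemma 10.** *Let $q$ be a tip of $A$, and let $p\in A^+$ satisfy $d(p,q)\ge R_0$. Let $\beta$ be a ray from $q$ with $(\beta_t|p)_q\le\kappa$ for all $t$. Then*
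$$(x|\beta_t)_q\le R_0\qquad(x\in A^+,\ t\ge0).\tag{9}$$
*Moreover, $\beta$ avoids $A$, and it meets $A^+$ only within graph distance $T_0$ of $q$.*

*Proof.* Let $q$ maximize $d(o,\cdot)$ on $A^+$. Then $(o|x)_q\ge d(x,q)/2$ for every $x\in A^+$, including $x=p$.

If $d(x,q)\ge R_0$, hyperbolicity gives $(x|p)_q\ge R_0/2-\delta>\kappa+\delta$, so (3) gives $(x|\beta_t)_q\le K$. If $d(x,q)<R_0$, then (9) is trivial. This proves (9).

If $\beta_t\in A^+$, taking $x=\beta_t$ in (9) gives $d(q,\beta_t)\le R_0$. Hence $t<T_0$ by (8).

Finally, apply Lemma 3(ii) to $o$ and $q$. It gives a ray $\beta'$ from $q$ with
$$d(o,\beta'_{T_0})\ge d(o,q)+2R_0-2\kappa>d(o,q).$$
So $\beta'_{T_0}\notin A^+$, and therefore $\rho(q,A)>L-T_0=T_0$. It follows that $\beta$ avoids $A$. ∎

A *piece* is a SAW $\eta$ whose endpoints $u,v$ are feet of tips $p,q$ of $\eta$, with
$$d(p,q)\ge R_0\qquad\text{and}\qquad\rho(u,v)>3L.$$

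**Lemma 11.** *There is $T_1$ such that every piece, or its reverse, extends to a block by adding at most $T_1$ steps at each end.*

*Proof.* Take the rays $\alpha,\beta$ of Lemma 3(ii) for $p,q$. Reversing $\eta$ if necessary, assume that $\alpha$ is backward and $\beta$ is forward. The *left tail* is a shortest path from $u$ to $p$ followed by $\alpha$. The *right tail* is a shortest path from $v$ to $q$ followed by $\beta$. By Lemma 10 and the definition of a foot, each tail meets $\eta$ only at its first vertex.

The tails are disjoint. Indeed, by (4), a common vertex would lie on one of the two shortest paths, and hence in $\eta^+$. By Lemma 10 it would be within graph distance $L+T_0=3L/2$ of both $u$ and $v$. This contradicts $\rho(u,v)>3L$.

Each tail consists of at most $L+\kappa$ steps followed by a translate of a half-line of $\gamma$. By Lemma 3(i), the initial part meets that half-line only at bounded indices. Erase loops in each tail and attach both tails to $\eta$. This gives a bi-infinite SAW $\zeta$ of the form required in Lemma 5, with $i$ and $j$ a bounded number of steps before and after $\eta$.

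It remains to bound the Gromov products uniformly. Let $s\le j\le t$. Then $\zeta_t\in\beta$. The vertex $\zeta_s$ lies on $\alpha$, or in $\eta^+$, or at bounded distance from $q$. In these three cases $(\zeta_s|\zeta_t)_q$ is bounded by (4), by (9), or trivially. Since $\zeta_j$ is at bounded distance from $q$, the product $(\zeta_s|\zeta_t)_{\zeta_j}$ is bounded too. The argument at $i$ is symmetric. Now apply Lemma 5. ∎

Let $P_R$ be the kernel of the pieces of length at least $R$.

**Corollary 12.** *We have $\|P_0\|<\infty$, and $\|P_R\|\to0$ as $R\to\infty$.*

*Proof.* Let $J(x,m)$ be 1 if the marker $m$ is within distance $T_1+N$ of $x$, and 0 otherwise. Its row and column sums are bounded, so $\|J\|<\infty$.

Let $P'_R$ be the part of $P_R$ coming from pieces that extend without reversal. Such a piece is determined by its endpoints and its block. The size of that block lies between $|\eta|-N$ and $|\eta|+2T_1$. Hence
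$$P'_R\le z^{-2T_1}JB_{R-N}J^{\mathsf T},\qquad P_R\le P'_R+(P'_R)^{\mathsf T}.$$
Apply Proposition 9. ∎

## 6. The critical two-point function

The pseudometric $d$ need not be proper, so there may be arbitrarily long SAWs of bounded $d$-diameter. We deal with these first.

**Lemma 13.** *For every $r$, the kernel of the SAWs $\omega$ with $\operatorname{diam}_d\omega^+\le r$ has finite norm.*

*Proof.* Define the *span* of a finite nonempty set $A$ by
$$\sigma(A)=\max_{p,q\in A^+}\left(d(p,q)-\frac{\rho(p,A)+\rho(q,A)}{2L+1}\right).$$
It is monotone under inclusion, is at most $\operatorname{diam}_dA^+$, and takes values in $(2L+1)^{-1}\mathbb Z_{\ge0}$. Since $d$ is integer-valued and the subtracted term is less than 1, any maximizing pair realizes the diameter of $A^+$. Both its points are therefore tips.

Suppose that $A'\subset A$ have equal spans. A maximizing pair $p,q$ for $A'$ is then maximizing for $A$, with $\rho(p,A')=\rho(p,A)$ and $\rho(q,A')=\rho(q,A)$. Consequently
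$$A'\text{ contains feet of two tips of }A\text{ at }d\text{-distance at least }2R_0.\tag{10}$$

We prove by induction on $s$ that the kernel of SAWs of span $s$ has finite norm. Call a SAW *thin* if it has length at most 1, or if deleting its endpoints leaves a walk of span less than $s$. Subwalks of thin walks are thin. By induction and bounded degree, the kernel $\Theta$ of thin walks has finite norm.

Let $\omega[0,n]$ have span $s$. Choose $0=t_0<\dots<t_k=n$ greedily, taking $t_{i+1}$ maximal such that $\omega[t_i,t_{i+1}]$ is thin. By maximality, the disjoint sets
$$A_i=\omega[t_i+1,t_{i+1}]\qquad(0\le i\le k-2)$$
all have span $s$.

Let $M$ exceed the size of every ball of radius $3L$ in $G$. If $k\le M+1$, then $\omega$ is a concatenation of at most $M+1$ thin walks.

Otherwise, use (10) to choose a foot $u\in A_0$ of a tip $p$ of $\omega$. By (10) and the triangle inequality, each of the last $M$ sets $A_i$ contains a foot of a tip at $d$-distance at least $R_0$ from $p$. These $M$ feet are distinct, so one of them, $v$, satisfies $\rho(u,v)>3L$.

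By heredity, the subwalk from $u$ to $v$ is a piece. It is preceded by one thin walk and followed by at most $M+1$ thin walks. So the kernel of walks of span $s$ is at most
$$\Theta^{M+1}+\Theta P_0\Theta^{M+1},$$
which has finite norm. Only finitely many values of $s$ are at most $r$, so the lemma follows. ∎

**Proposition 14.** $\|Z\|<\infty$.

*Proof.* By Corollary 12, choose $R>\max(R_0,5L)$ such that $\|P_{R-2L}\|\le\frac12$. Let $W$ be the kernel of SAWs with $\operatorname{diam}_d\omega^+\le2R$. Its norm is finite by Lemma 13.

Call a SAW *exposed* if its first vertex is a foot of one of its tips. Let $U_n$ be the kernel of exposed SAWs of length at most $n$, with $U_{-1}=0$.

Suppose that $\omega$ starts at a foot $u$ of a tip $p$. Let $q$ be a point of $\omega^+$ that is $d$-farthest from $p$. Then $q$ is a tip; let $v$ be a foot of $q$.

If $d(p,q)<R$, then $\omega$ is counted by $W$. Otherwise
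$$\rho(u,v)\ge d(p,q)-2L\ge R-2L>3L.$$
By heredity, the part of $\omega$ up to $v$ is then a piece of length at least $R-2L$, and the remainder is a shorter exposed walk. Therefore
$$U_n\le W+P_{R-2L}U_{n-1}.$$
By induction, $\|U_n\|\le2\|W\|$ for all $n$. By monotone convergence, the kernel $U$ of all exposed walks satisfies the same bound.

Every SAW has a tip. Cutting at a foot of that tip expresses the walk as a reversed exposed walk followed by an exposed walk. Hence $Z\le U^{\mathsf T}U$. ∎

## 7. Proof of Theorem 1

Constants may change from line to line.

**Inequality (1), and parts (c) and (d).** Since $S_{i+j}\le S_iS_j$ entrywise,
$$(n+1)z^nS_n\le\sum_{i=0}^n(z^iS_i)(z^{n-i}S_{n-i})\le Z^2.$$
By Proposition 14, $z^n\|S_n\|<1$ for some $n$. Submultiplicativity gives (1).

Part (c) follows because $S_n(x,y)=0$ for $n<\rho(x,y)$ and $\sum_yZ(x,y)^2\le\|Z\|^2$. For (d), the number of polygons of length $n$ through $x$ is at most the sum of $S_{n-1}(x,y)$ over the neighbours $y$ of $x$.

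**Part (b).** We give the standard bubble argument (compare [17, §1.5] and [12]) in the quasi-transitive setting. For $\lambda\in[z/2,z)$, put
$$Z_\lambda=\sum_n\lambda^nS_n,\qquad\chi_x(\lambda)=\sum_nc_n(x)\lambda^n.$$

Let $x,y$ be neighbours. A SAW from $x$ either visits $y$, in which case we split it there, or avoids $y$, in which case we prepend $y$. Thus $\chi_x\le(\|Z\|+1/\lambda)\chi_y$. By quasi-transitivity, all the $\chi_x$ are uniformly comparable.

The sequence $e_n=z^n\max_xc_n(x)$ is submultiplicative and satisfies $e_n^{1/n}\to1$. So $e_n\ge1$. Summing over orbit representatives and using comparability gives
$$\chi_x(\lambda)\ge\frac{c}{z-\lambda}.\tag{11}$$

Now take a SAW $\omega$ from $o$ to $x$ and a SAW $\omega'$ from $x$. Let $w$ be the first vertex of $\omega$ that lies on $\omega'$. Following $\omega$ to $w$ and then continuing along $\omega'$ gives a SAW from $o$ with a marked vertex. What remains is a SAW from $w$ to $x$ and a SAW from $x$ to $w$. This decomposition is injective, so
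$$c\chi_o^2\le\sum_xZ_\lambda(o,x)\chi_x\le\|Z\|^2\,\frac{d}{d\lambda}(\lambda\chi_o).$$
Hence the derivative of $1/(\lambda\chi_o)$ is at most $-c$. Integrating up to $z$ gives $\chi_o(\lambda)\le C/(z-\lambda)$.

Taking $\lambda=z(1-\frac1{n+2})$ gives $\sum_{k\le n}e_k\le C_1(n+1)$. At most a third of the indices $k\in\{0,\dots,n\}$ have $e_k>3C_1$. So some $k$ has both $e_k\le3C_1$ and $e_{n-k}\le3C_1$, and therefore $e_n\le9C_1^2$. This is the upper bound in (b).

For $m\ge n$ we now have $z^mc_m(x)\le9C_1^2z^nc_n(x)$. Therefore
$$\limsup_{\lambda\uparrow z}\,(z-\lambda)\chi_x(\lambda)\le Cz^nc_n(x),$$
and (11) gives the lower bound.

**Part (a).** Let $\Delta$ be the maximum degree. By Cauchy–Schwarz and (1),
$$\sum_{y:\,\rho(x,y)\le\varepsilon n}S_n(x,y)\le(\Delta+1)^{\varepsilon n/2}\|S_n\|\le Ce^{-cn}\mu^n\tag{12}$$
for sufficiently small $\varepsilon>0$. Divide by $c_n(x)$ and use (b).

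**Part (e).** Split the walk at times $i<j$. Apply (12) to the middle part and (b) to the other two parts. This gives
$$\mathbb P_{n,x}\big(\rho(\omega_i,\omega_j)\le\varepsilon(j-i)\big)\le Ce^{-c(j-i)}.$$
A union bound over pairs with $j-i\ge C'\log n$, for large $C'$, proves the first assertion. On that event, $\omega$ is a quasi-geodesic with a fixed multiplicative constant and additive constant $O(\log n)$. The Morse lemma gives the second assertion. ∎
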